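\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\wB}{\widetilde B}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Inner amenability is not a W$^*$-invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct two finitely presented icc groups with isomorphic II$_1$ factors, exactly one of which is inner amenable. This settles, in the negative, the question of whether inner amenability of a group is determined by its von Neumann algebra. It also provides a finitely presented inner amenable icc group whose II$_1$ factor does not have property Gamma.
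\end{abstract}

\maketitle

\section{Introduction}

Central sequences have served to tell II$_1$ factors apart ever since Murray and von Neumann introduced property Gamma \cite{MvN43}. Their counterpart for groups is due to Effros \cite{Ef75}: a countable group $G$ is {\it inner amenable} if it carries a conjugation invariant mean which vanishes on finite sets. Effros showed that an icc group $G$ is inner amenable whenever $L(G)$ has property Gamma, and asked about the converse. A counterexample was found by Vaes \cite{Va12}, and a finitely generated one appeared very recently in \cite{FG26}.

A positive answer to Effros' question would have identified inner amenability with a property of $L(G)$. Vaes' example therefore left a more basic problem open: does $L(G)$ detect inner amenability at all? In other words, if $L(G)\cong L(G')$ and $G$ is inner amenable, must $G'$ be inner amenable? This is recorded as unknown, for instance, by Hayes and Kunnawalkam Elayavalli \cite{HKE26}.

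Several results come close to a positive answer. Inner amenability is determined by the reduced C$^*$-algebra together with its canonical trace \cite{HKE26}. Inner amenable groups are never properly proximal \cite{BIP21}, and proper proximality does depend only on the von Neumann algebra \cite{IPR24}. Moreover, the von Neumann algebra of a non-amenable inner amenable group does not embed in a free group factor \cite{DKEP23}. On the other hand, inner amenability is known not to be an invariant of measure equivalence \cite{DTW20}.

We show here that the answer is negative, even among finitely presented groups.

\subsection{Construction and statement of the result}\label{construction}

Our starting point is an operation used by Dixmier and Lance \cite{DL69} and by McDuff \cite{MD69}: one adjoins to a group a generator which commutes with a prescribed subgroup $\Sigma$. Boutonnet, Chifan and Ioana \cite{BCI17} observed that this makes $L(\Sigma)$ {\it residual} with a universal constant: the distance from any vector to $L(\Sigma)$ is controlled by two commutators. They then used nets of residual subalgebras to distinguish ultrapowers. We apply the operation to two subgroups $\Sigma_0<\Sigma_1$ of one group, and arrange that the resulting factor forgets which of the two was used, while the resulting group does not.

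Let $\kk$ be the field with two elements, let $x$ be an indeterminate and put $y=1+x+x^2$. Consider the ring $R=\kk[x,x^{-1},y^{-1}]$ and the group of units $Q=\langle x,y\rangle\cong\Z^2$. Elements of $R$ can be evaluated at $1$, and we put
\[\partial g=\frac{g+g(1)}{1+x}\in R,\qquad\text{for } g\in R.\]
Let $V=R^2$ and $W=\{(f,g)\in V\,|\,g(1)=0\}$. Thus $W$ is a free $R$-module with basis $w_1=(1,0)$, $w_2=(0,1+x)$, and $V=W\cup(W+v)$, where $v=(0,1)$. We let $Q$ act on $V$ by multiplication, and we define further automorphisms of the group $V$ by
\[\rho(f,g)=(g,f+g),\qquad \delta(f,g)=(f+\partial g,g),\qquad \theta_r(f,g)=(f+g(1)r,g),\]
where $r\in R$. The group $\Theta=\{\theta_r\,|\,r\in R\}$ is normalized by $Q$. Put
\[B=V\rtimes Q,\quad \wB=V\rtimes\langle\Theta,Q\rangle,\quad P_1=V\rtimes\langle Q,\rho\rangle,\quad P_2=V\rtimes\langle\Theta,Q,\delta\rangle.\]

One more group is needed, whose only purpose is to place $W$ in the center of a finitely generated subgroup. Let $\bar Q=\{\bar q\,|\,q\in Q\}$ be a copy of $Q$. We let $P_3$ be generated by $\wB\times\bar Q$ and three elements $c,d_1,d_2$, subject to the following relations:
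\begin{itemize}
\item $c,d_1,d_2$ commute with $v,w_1,w_2,\theta_1$;
\item $d_1,d_2$ commute with $x$ and $y$, while $c$ commutes with $x\bar x$ and $y\bar y$;
\item $cd_ic^{-1}d_i^{-1}=w_i$, for $i=1,2$.
\end{itemize}
We check in Lemma \ref{P3} that $\wB$ embeds in $P_3$.

\begin{definition}\label{groups}
Consider the subgroups $\Sigma_0=\langle\bar Q,c,d_1,d_2\rangle$ and $\Sigma_1=\langle\Sigma_0,v\rangle$ of $P_3$. For a countable group $\Gamma$, we put
\begin{itemize}
\item $H(\Gamma)=P_1*_B(B\times\Gamma)*_B(P_2*_{\wB}P_3)$;
\item $G_0(\Gamma)=H(\Gamma)*_{\Sigma_0}(\Sigma_0\times\Z/2\Z)$;
\item $G_1(\Gamma)=H(\Gamma)*_{\Sigma_1}(\Sigma_1\times\Z)$.
\end{itemize}
\end{definition}

\begin{theorem}\label{main}
Let $\Gamma$ be a countable group, possibly trivial.

Then $G_0(\Gamma)$ and $G_1(\Gamma)$ are icc and $L(G_0(\Gamma))\cong L(G_1(\Gamma))$. The group $G_1(\Gamma)$ is inner amenable, while $G_0(\Gamma)$ is not. If $\Gamma$ is finitely generated (respectively, finitely presented), then so are both groups.
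\end{theorem}

The proof has two independent parts.
\begin{itemize}
\item In Section \ref{sectioniso} we identify the two factors. The subgroup $\Sigma_0$ has index two in $\Sigma_1$, and the corresponding automorphism of $L(\Sigma_1)$ turns out to be implemented by a unitary $z\in L(H(\Gamma))$. This lets us exchange one amalgam for the other; see Theorem \ref{iso}.
\item In Section \ref{sectiongap} we distinguish the two groups. In $G_0(\Gamma)$, the subgroup $\Sigma_0$ and its conjugates are residual. Intersecting them confines almost central vectors to $W$, where a paradoxical decomposition rules them out. In $G_1(\Gamma)$ they may spread over all of $V$, and there we construct them explicitly; see Theorem \ref{gap}.
\end{itemize}
The two parts are compatible because $z$ is an infinite sum of partial isometries. Vectors which almost commute with each group element need not almost commute with $z$. A similar phenomenon underlies the result of Hjorth and Kechris that spectral gap is not an orbit equivalence invariant \cite{HK05}. The idea of obtaining inner amenability from large finite subgroups, without creating central sequences, is Vaes' \cite{Va12}.

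Our first corollary strengthens the counterexamples to Effros' question from \cite{Va12,FG26}, and shows that a single factor can come from many groups of each kind.

\begin{corollary}\label{cor1}
There is a finitely presented inner amenable icc group whose II$_1$ factor does not have property Gamma. Moreover, there is a II$_1$ factor which is the von Neumann algebra of a continuum of non-isomorphic finitely generated inner amenable groups, and also of a continuum of non-isomorphic finitely generated groups which are not inner amenable.
\end{corollary}

The reduced C$^*$-algebras of our groups are very different. In particular, C$^*$-simplicity is not a W$^*$-invariant either.

\begin{corollary}\label{cor2}
Let $\Gamma$ be a countable group.

Then $C^*_r(G_0(\Gamma))$ is simple and has a unique trace, while $C^*_r(G_1(\Gamma))$ has neither property.
\end{corollary}

\section{Preliminaries}

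\subsection{Terminology}
For a countable group $G$, we write $(u_g)_{g\in G}$ for the canonical unitaries of $L(G)$ and $\tau$ for its canonical trace. The algebra $L(G)$ is a factor exactly when $G$ is {\it icc}, meaning that every conjugacy class other than $\{e\}$ is infinite. We write $E_A$ for the trace preserving conditional expectation onto a von Neumann subalgebra $A$. If $G=G'*_KG''$, then $L(G')$ and $L(G'')$ are {\it free over} $A=L(K)$: a non-empty product of elements of $\ker E_A$, taken alternately from $L(G')$ and $L(G'')$, lies in $\ker E_A$.

For $\xi\in\ell^2(G)$ and $F\subset G$, we put $\nu_\xi(F)=\sum_{h\in F}|\xi(h)|^2$ and $[u_g,\xi]=u_g\xi-\xi u_g$. The triangle inequality in $\ell^2(F)$ gives
\begin{equation}\label{triangle}
\big|\nu_\xi(gFg^{-1})^{1/2}-\nu_\xi(F)^{1/2}\big|\leq\|[u_g,\xi]\|_2,\qquad\text{for all } g\in G.
\end{equation}
By \cite{Ef75}, if $G$ is inner amenable, then there are unit vectors $\xi_n\in\ell^2(G)$ such that $\xi_n(e)=0$ and $\|[u_g,\xi_n]\|_2\to0$, for all $g\in G$.

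\subsection{Residual subgroups}
The next estimate is obtained by combining Lemma 2.8 and the proof of Lemma 2.9 in \cite{BCI17}. Since it matters to us that the two unitaries are group elements, we recall the argument.

\begin{lemma}\label{residual}
Let $\Sigma<H$ and $C$ be countable groups, and let $G=H*_\Sigma(\Sigma\times C)$. Let $s\in C\setminus\{e\}$, and let $b\in H$ satisfy $b^k\notin\Sigma$, for all $k\neq0$.

Then every $\xi\in\ell^2(G)$ satisfies
\[\nu_\xi(G\setminus\Sigma)^{1/2}\leq14\max\{\|[u_s,\xi]\|_2,\|[u_b,\xi]\|_2\}.\]
\end{lemma}

{\it Proof.}
Let $F\subset G\setminus\Sigma$ consist of the elements whose reduced form begins with a letter from $\Sigma\times C$. If the reduced form of $g\in G\setminus\Sigma$ begins with a letter from $H$, then $s^{-1}gs\in F$. Hence $F\cup sFs^{-1}=G\setminus\Sigma$. If $g\in F$ and $k\neq0$, then the reduced form of $b^kgb^{-k}$ begins with a letter from $H\setminus\Sigma$. Hence $F$, $bFb^{-1}$ and $b^{-1}Fb$ are disjoint subsets of $G\setminus\Sigma$.

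Let $\eta=\nu_\xi(G\setminus\Sigma)$ and let $\eps$ be the maximum in the statement. By \eqref{triangle}, we have $|\nu_\xi(gFg^{-1})-\nu_\xi(F)|\leq2\eps\sqrt\eta$, for $g\in\{s,b,b^{-1}\}$. Therefore
\[3\nu_\xi(F)-4\eps\sqrt\eta\leq\eta\leq2\nu_\xi(F)+2\eps\sqrt\eta.\]
Eliminating $\nu_\xi(F)$ gives $\eta\leq14\eps\sqrt\eta$.
\hfill$\blacksquare$

\subsection{The groups $H(\Gamma)$}
We now establish the algebraic properties of the groups from Section \ref{construction}. Note that $Q$ generates $R$ as an additive group, and that $q(1)=1$, for all $q\in Q$. The automorphism $\rho$ has order $3$ and commutes with $Q$. The group $\Theta$ fixes $W$ pointwise, so that $W$ is central in $V\rtimes\Theta$. The involution $\delta$ commutes with $\Theta$. Finally, using that $q\,\partial(q^{-1}g)=\partial g+g(1)\,\partial q$, we get
\begin{equation}\label{relations}
\theta_r\theta_{r'}=\theta_{r+r'},\qquad q\theta_rq^{-1}=\theta_{qr},\qquad q\delta q^{-1}=\delta\theta_{\partial q},
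\end{equation}
for all $r,r'\in R$ and $q\in Q$.

The group $P_3$ is modelled on P. Hall's finitely generated solvable groups with infinitely generated center \cite{Ha54}.

\begin{lemma}\label{P3}
The following hold.
\begin{enumerate}
\item The natural homomorphism $\wB\to P_3$ is injective.
\item $\Sigma_0$ commutes with $V\rtimes\Theta$.
\item $\Sigma_0\cap B=W$. In particular, $\Sigma_1=\Sigma_0\times\langle v\rangle$ and $V\subset\Sigma_1$.
\end{enumerate}
\end{lemma}

{\it Proof.}
(1) Since $W$ is central in $V\rtimes\Theta$ and the module multiplication $R\times W\to W$ is biadditive, the formula
\[(h,r,w)(h',r',w')=\big(hh'\cdot(rw'),\,r+r',\,w+w'\big)\]
defines a group law on the set $N=(V\rtimes\Theta)\times R\times W$. The group $Q\times\bar Q$ acts on $N$ by automorphisms, with $q\bar p$ acting by
\[(h,r,w)\mapsto(qhq^{-1},\,qp^{-1}r,\,pw).\]
The semidirect product $N\rtimes(Q\times\bar Q)$ contains $(V\rtimes\Theta)\rtimes(Q\times\bar Q)=\wB\times\bar Q$. The elements $c=(e,1,0)$ and $d_i=(e,0,w_i)$ commute with $V\rtimes\Theta$. Moreover, $d_i$ is fixed by $Q$, $c$ is fixed by every $q\bar q$, and $cd_i=(w_i,1,w_i)=w_id_ic$. Thus the inclusion of $\wB\times\bar Q$ extends to a homomorphism $P_3\to N\rtimes(Q\times\bar Q)$, which proves (1).

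\noindent(2) The group $V\rtimes\Theta$ is generated by the $Q$-conjugates of $v,w_1,w_2,\theta_1$. Each $d_i$ commutes with these four elements and with $Q$, hence with $V\rtimes\Theta$. The same argument applies to $c$, because $q$ and $q\bar q$ act on $\wB$ by the same conjugation. Finally, $\bar Q$ commutes with $\wB$ by definition.

\noindent(3) Any $q\in Q$ commutes with $\bar Q,d_1,d_2$, and $qcq^{-1}=\bar q^{-1}c\bar q$. So $Q$ normalizes $\Sigma_0$. As $w_1,w_2\in\Sigma_0$, it follows that $W\subset\Sigma_0$. Conversely, $Q$ acts faithfully on $V$, so (2) implies that $\Sigma_0\cap B\subset V$. It remains to see that $v\notin\Sigma_0$. The subgroup $(W\times\Theta)\rtimes Q$ has index two in $\wB$. It contains $w_1,w_2$, so the associated homomorphism $\wB\to\Z/2\Z$ extends to a homomorphism $P_3\to\Z/2\Z$ which is trivial on $\bar Q,c,d_1,d_2$. This extension is trivial on $\Sigma_0$, but not on $v$.
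\hfill$\blacksquare$

The next lemma is an instance of a method of Baumslag \cite{Ba73}.

\begin{lemma}\label{baumslag}
The group $R^k\rtimes Q$ is finitely presented, for every $k\geq1$.
\end{lemma}

{\it Proof.}
Consider the group $G$ with generators $x,y,a_1,\dots,a_k$ and relations
\[[x,y]=a_i^2=e,\qquad ya_iy^{-1}=a_{i,0}a_{i,1}a_{i,2},\qquad[a_{i,0},a_{j,n}]=e,\]
for $1\leq i,j\leq k$ and $0\leq n\leq2$, where $a_{i,n}$ stands for $x^na_ix^{-n}$.

Suppose that, for some $l\geq2$, the elements $a_{i,m}$ and $a_{j,n}$ commute whenever $|m-n|\leq l$. Conjugating $[a_{i,0},a_{j,l-1}]=e$ by $y$ shows that $a_{i,0}a_{i,1}a_{i,2}$ commutes with $a_{j,l-1}a_{j,l}a_{j,l+1}$. Each factor of the first product commutes with each factor of the second, except possibly for the pair $a_{i,0},a_{j,l+1}$. Hence this pair commutes too. By induction, the group $A_0$ generated by all the $a_{i,n}$, $n\in\Z$, is abelian.

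Since $yA_0y^{-1}\subset A_0$, the increasing union $A=\bigcup_{n\geq0}y^{-n}A_0y^n$ is an abelian normal subgroup of $G$, and $G/A=Q$. The $\Z[Q]$-module $A$ is generated by $a_1,\dots,a_k$, which are annihilated by $2$ and by $y-(1+x+x^2)$. Thus $A$ is an $R$-module. The natural map $G\to R^k\rtimes Q$ sends its generators $a_1,\dots,a_k$ to a basis of $R^k$, and is therefore an isomorphism.
\hfill$\blacksquare$

\begin{corollary}\label{structure}
Let $\Gamma$ be a countable group.
\begin{enumerate}
\item If $\Gamma$ is finitely generated (respectively, finitely presented), then so are $G_0(\Gamma)$ and $G_1(\Gamma)$.
\item $V$ is normal in $G_1(\Gamma)$, and the image of $G_1(\Gamma)$ in $\operatorname{Aut}(V)$ is generated by $x,y,\rho,\delta,\theta_1$.
\item Inside $H(\Gamma)$, we have $\Sigma_0\cap\rho\Sigma_0\rho^{-1}\subset W$.
\end{enumerate}
\end{corollary}

{\it Proof.}
(1) The group $B=R^2\rtimes Q$ has finite index in $P_1$. By \eqref{relations}, $\delta$ normalizes $\langle\Theta,Q\rangle$, and $(W\times\Theta)\rtimes Q\cong R^3\rtimes Q$ has finite index in $\wB$ and in $P_2$. By Lemma \ref{baumslag}, the groups $B,\wB,P_1,P_2$ are finitely presented, hence so is $P_3$. Therefore $H(\Gamma)$ is finitely generated, or finitely presented, whenever $\Gamma$ is. Since $\Sigma_0$ and $\Sigma_1$ are finitely generated, passing to $G_0(\Gamma)$ or $G_1(\Gamma)$ adds one generator and finitely many relations.

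\noindent(2) The groups $P_1$ and $P_2$ normalize $V$. By Lemma \ref{P3}, the remaining generators, namely $\Gamma$, $\Sigma_0$ and the added copy of $\Z$, commute with $V$. Finally, $\Theta$ is generated by the $Q$-conjugates of $\theta_1$.

\noindent(3) Write $H(\Gamma)=P_1*_BP$, where $P\supset P_3$. If $g\in P\setminus B$, then $\rho^{-1}g\rho$ is a reduced word of length three, so it does not lie in $P$. Hence $\Sigma_0\cap\rho\Sigma_0\rho^{-1}\subset\Sigma_0\cap B=W$.
\hfill$\blacksquare$

\section{Identifying the group factors}\label{sectioniso}

The isomorphism in Theorem \ref{main} is a special case of the following result.

\begin{theorem}\label{iso}
Let $\Sigma<H$ be countable groups, let $v\in H\setminus\Sigma$ be an element of order two which commutes with $\Sigma$, and put $K=\Sigma\times\langle v\rangle$. Assume that there are $h_n\in H$, $n\geq1$, which commute with $\Sigma$, and such that the elements $k_n=h_nvh_n^{-1}v$ are pairwise distinct and belong to $\Sigma$.

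Then there is a trace preserving isomorphism
\[L\big(H*_K(K\times\Z)\big)\cong L\big(H*_\Sigma(\Sigma\times\Z/2\Z)\big)\]
which is the identity on $L(H)$.
\end{theorem}

For the rest of this section we keep these assumptions. Let $G=H*_\Sigma(\Sigma\times\Z/2\Z)$ and $A=L(K)$. Denote by $s$ the generator of $\Z/2\Z$, and by $D=\langle v\rangle*\langle s\rangle$ the infinite dihedral group. Since $K*_\Sigma(\Sigma\times\langle s\rangle)=\Sigma\times D$, we have
\begin{equation}\label{split}
G=H*_K(\Sigma\times D).
\end{equation}
Let $\beta$ be the automorphism of $A$ which is the identity on $L(\Sigma)$ and sends $u_v$ to $-u_v$.

\subsection{Implementing $\beta$ twice}
We first find a unitary implementing $\beta$ on each side of the amalgam \eqref{split}.

\begin{lemma}\label{a}
There is a unitary $a\in L(D)$ such that $\operatorname{Ad}a$ restricts to $\beta$ on $A$, $E_A(a^n)=0$ for all $n\neq0$, and $L(D)$ is generated by $a$ and $u_v$.
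\end{lemma}

{\it Proof.}
Identify $L(\langle vs\rangle)$ with $L^\infty(\T)$, so that $u_{vs}$ is the identity function and $\tau$ is the Haar integral. As $v$ conjugates $vs$ to its inverse, $\operatorname{Ad}u_v$ is induced by the map $\zeta\mapsto\bar\zeta$. Define $a\in L^\infty(\T)$ by
\[a(\zeta)=\zeta\ \text{ if }\operatorname{Im}\zeta>0,\qquad a(\zeta)=-\bar\zeta\ \text{ if }\operatorname{Im}\zeta<0.\]
Up to a null set, $a$ is a measure preserving bijection of $\T$. Hence $a$ generates $L^\infty(\T)$, and $\tau(a^n)=0$ for $n\neq0$. The first fact implies that $a$ and $u_v$ generate $L(D)$. Since $\langle vs\rangle\cap K=\{e\}$, the second gives $E_A(a^n)=0$. Finally, $a(\bar\zeta)=-a(\zeta)$, that is, $a$ anticommutes with $u_v$. As $a$ commutes with $L(\Sigma)$, it implements $\beta$.
\hfill$\blacksquare$

\begin{lemma}\label{z}
There is a unitary $z\in L(H)$ such that $\operatorname{Ad}z$ restricts to $\beta$ on $A$.
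\end{lemma}

{\it Proof.}
Since $h_n$ and $v$ commute with $\Sigma$, each $k_n$ is central in $K$. Since $k_nv=h_nvh_n^{-1}$ has order two, $k_n^2=e$. So the $k_n$ span an infinite vector space over $\kk$. After passing to a subsequence, we may assume that they are linearly independent. Then
\[p_n=\frac{1-u_{k_n}}2\prod_{i<n}\frac{1+u_{k_i}}2,\qquad n\geq1,\]
are mutually orthogonal central projections of $A$ with $\tau(p_n)=2^{-n}$. In particular, $\sum_np_n=1$. Each $p_n$ belongs to $L(\Sigma)$, hence commutes with $u_{h_n}$. Therefore
\[z=\sum_{n\geq1}p_nu_{h_n}\]
is a unitary in $L(H)$ which commutes with $L(\Sigma)$. Since $p_nu_{k_n}=-p_n$, we also have $zu_v=\sum_np_nu_{k_n}u_vu_{h_n}=-u_vz$.
\hfill$\blacksquare$

\subsection{Proof of Theorem \ref{iso}}
By Lemmas \ref{a} and \ref{z}, the unitary $b=z^*a$ commutes with $A$. Let $t$ be the generator of $\Z$ in $G'=H*_K(K\times\Z)$. Then there is a homomorphism $\pi$ from $G'$ to the unitary group of $L(G)$ such that $\pi(t)=b$ and $\pi(h)=u_h$, for all $h\in H$. The von Neumann algebra generated by $\pi(G')$ contains $L(H)$ and $a=zb$, so it equals $L(G)$. It is therefore enough to prove that $\tau(\pi(g))=0$, for every $g\in G'\setminus\{e\}$. This is clear if $g\in H$.

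For the remaining elements we use the following form of Britton's lemma, familiar from HNN extensions of von Neumann algebras \cite{Ue05}.

{\bf Claim.} Let $m\geq1$, $\eps_1,\dots,\eps_m\in\{\pm1\}$ and $y_0,\dots,y_m\in L(H)$. Assume that $E_A(y_i)=0$ whenever $0<i<m$ and $\eps_i\neq\eps_{i+1}$. Then $\tau(y_0a^{\eps_1}y_1\cdots a^{\eps_m}y_m)=0$.

To prove the claim, write each $y_i$ as the sum of $E_A(y_i)$ and $y_i-E_A(y_i)$. We may thus assume that each $y_i$ lies in $A$ or in $\ker E_A$, and that the latter holds at every change of sign. Cut the word at the letters $y_i$ of the second kind. Since $a$ normalizes $A$ and the sign is constant on each remaining block, every such block belongs to $Aa^n$, for some $n\neq0$. By Lemma \ref{a}, it belongs to $L(\Sigma\times D)\cap\ker E_A$. The claim follows, since $L(H)$ and $L(\Sigma\times D)$ are free over $A$.

Now let $g\in G'\setminus H$. We can write $g=g_0t^{\eps_1}g_1\cdots t^{\eps_m}g_m$, where $m\geq1$, $\eps_i=\pm1$, $g_i\in H$, and $g_i\notin K$ whenever $0<i<m$ and $\eps_i\neq\eps_{i+1}$. Substituting $\pi(t)=z^*a$ and $\pi(t^{-1})=a^{-1}z$, we get $\pi(g)=y_0a^{\eps_1}y_1\cdots a^{\eps_m}y_m$, with $y_i\in L(H)$. If $(\eps_i,\eps_{i+1})=(1,-1)$, then $y_i=u_{g_i}$. If $(\eps_i,\eps_{i+1})=(-1,1)$, then $y_i=zu_{g_i}z^*$. In both cases $E_A(y_i)=0$, because $g_i\notin K$ and $z$ normalizes $A$. The claim gives $\tau(\pi(g))=0$.
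\hfill$\blacksquare$

\section{Distinguishing the groups}\label{sectiongap}

\subsection{Almost central vectors and proof of the main results}
We continue to denote by $s$ the generator of the copy of $\Z/2\Z$ added in $G_0(\Gamma)$.

\begin{theorem}\label{gap}
Let $\Gamma$ be a countable group.
\begin{enumerate}
\item Every $\xi\in\ell^2(G_0(\Gamma))$ with $\xi(e)=0$ satisfies
\[\|\xi\|_2\leq100\max_{g\in\{s,x,\rho,\delta\}}\|[u_g,\xi]\|_2.\]
\item There are probability measures $\mu_n$ on $V$ which converge to zero pointwise and satisfy $\|g\mu_ng^{-1}-\mu_n\|_1\to0$, for every $g\in G_1(\Gamma)$.
\end{enumerate}
\end{theorem}

Before proving this, we derive the results stated in the introduction.

{\bf Proof of Theorem \ref{main}.}
We apply Theorem \ref{iso} to $H=H(\Gamma)$, $\Sigma=\Sigma_0$, $v=(0,1)$ and $h_n=\theta_{x^n}$. By Lemma \ref{P3}, $v$ and $h_n$ commute with $\Sigma_0$, $v\notin\Sigma_0$, and $K=\Sigma_1$. The elements $k_n=\theta_{x^n}(v)+v=(x^n,0)$ are pairwise distinct and lie in $W\subset\Sigma_0$. Hence $L(G_0(\Gamma))\cong L(G_1(\Gamma))$.

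By Theorem \ref{gap}(1), $G_0(\Gamma)$ is not inner amenable and $L(G_0(\Gamma))$ has trivial center. Thus both groups are icc. Any weak$^*$ cluster point of the measures from Theorem \ref{gap}(2) is a conjugation invariant mean on $G_1(\Gamma)$ which vanishes on finite sets. The last assertion is Corollary \ref{structure}(1).
\hfill$\blacksquare$

{\bf Proof of Corollary \ref{cor1}.}
By Theorem \ref{gap}(1), the factor $L(G_1(\{e\}))\cong L(G_0(\{e\}))$ does not have property Gamma. So $G_1(\{e\})$ satisfies the first assertion.

For $\alpha\in\{0,1\}$ we have $G_\alpha(\Gamma)=G_\alpha(\{e\})*_B(B\times\Gamma)$, hence
\[L(G_\alpha(\Gamma))=L(G_\alpha(\{e\}))*_{L(B)}\big(L(B)\bar\otimes L(\Gamma)\big).\]
By \cite{Ha54}, there is a continuum of non-isomorphic infinite finitely generated solvable groups $S$. The wreath products $\Gamma_S=(\Z/2\Z)\wr S$ are finitely generated, amenable and icc, so their factors are all isomorphic by Connes' theorem \cite{Co76}. Together with Theorem \ref{main}, this shows that $L(G_\alpha(\Gamma_S))$ depends on neither $S$ nor $\alpha$. On the other hand, $G_\alpha(\Gamma_S)$ contains $S$, and a countable group has only countably many finitely generated subgroups. So, for each $\alpha$, these groups fall into a continuum of isomorphism classes.
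\hfill$\blacksquare$

{\bf Proof of Corollary \ref{cor2}.}
The group $G_1(\Gamma)$ has the non-trivial amenable normal subgroup $V$. The quotient map therefore induces a non-injective $*$-homomorphism $C^*_r(G_1(\Gamma))\to C^*_r(G_1(\Gamma)/V)$, which yields both a non-trivial ideal and a second trace.

For $G_0(\Gamma)$ we use the following case of a theorem of de la Harpe and Pr\'eaux \cite{HP11}: if $G=G'*_KG''$ is countable, $[G':K]\geq3$, $[G'':K]\geq2$ and $\bigcap_{g\in G'}gKg^{-1}=\{e\}$, then $C^*_r(G)$ is simple and has a unique trace. By Corollary \ref{structure}(3), the group $\bigcap_{h\in H(\Gamma)}h\Sigma_0h^{-1}$ is contained in $W$. It is invariant under $\rho$ and $\delta$, so it is trivial by Lemma \ref{paradox}(3) below. As $\Sigma_0$ has infinite index in $H(\Gamma)$, the theorem applies.
\hfill$\blacksquare$

It remains to prove the two parts of Theorem \ref{gap}, which we do in turn.

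\subsection{The spectral gap}
For $f\in R$, let $\ord f\in\{0,1,\dots,\infty\}$ be its order of vanishing at $1$. We partition the non-zero elements $(f,g)$ of $V$ into three sets:
\[X_1=\{\ord f<\ord g\},\qquad X_2=\{\ord f>\ord g\},\qquad X_3=\{\ord f=\ord g\}.\]
Partitions of this kind are standard in proofs of relative property (T); see \cite{Sh99}.

\begin{lemma}\label{paradox}
The following hold.
\begin{enumerate}
\item $\rho(X_1)=X_2$, $\rho(X_2)=X_3$ and $\rho(X_3)=X_1$.
\item $\delta\big((X_2\cup X_3)\cap W\big)\subset X_1$.
\item The only subgroup of $W$ which is invariant under $\rho$ and $\delta$ is $\{0\}$.
\end{enumerate}
\end{lemma}

{\it Proof.}
(1) On $X_1\cup X_2$ we have $\ord(f+g)=\min\{\ord f,\ord g\}$. On $X_3$ we have $\ord(f+g)>\ord g$, because $\kk$ has only one non-zero element. This gives three inclusions, which are equalities since $\rho$ permutes $V\setminus\{0\}$. It also shows that $\rho$ preserves $\min\{\ord f,\ord g\}$.

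\noindent(2) Let $(f,g)\in(X_2\cup X_3)\cap W$. Then $g\neq0$ and $g(1)=0$, so $\ord\partial g=\ord g-1<\ord f$. Hence
\begin{equation}\label{drop}
\ord(f+\partial g)=\ord g-1,
\end{equation}
and $\delta(f,g)\in X_1$.

\noindent(3) If such a subgroup is non-zero, choose in it a non-zero element $(f,g)$ for which $\min\{\ord f,\ord g\}$ is smallest. After applying a power of $\rho$, we may assume that $(f,g)\in X_3$. Then \eqref{drop} contradicts minimality.
\hfill$\blacksquare$

{\bf Proof of Theorem \ref{gap}(1).}
Put $G=G_0(\Gamma)$. Assume that $\|\xi\|_2=1$, write $\nu=\nu_\xi$, and let $\eps$ be the maximum in the statement. By \eqref{triangle}, conjugation by $\rho$ or $\delta$ changes the $\nu$-measure of any set by at most $2\eps$.

No non-trivial power of $x$ lies in $\Sigma_0$, since $\Sigma_0\cap B=W$. Lemma \ref{residual} thus gives $\nu(G\setminus\Sigma_0)\leq200\eps^2$. Put $\eta=\nu(G\setminus W)$. By Corollary \ref{structure}(3),
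\begin{equation}\label{eta}
\eta\leq\nu(G\setminus\Sigma_0)+\nu(G\setminus\rho\Sigma_0\rho^{-1})\leq400\eps^2+2\eps.
\end{equation}

By Lemma \ref{paradox}(1), both $\nu(X_2)$ and $\nu(X_3)$ are within $2\eps$ of $\nu(X_1)$. Using Lemma \ref{paradox}(2), we obtain
\[\nu(X_1)\geq\nu(X_2)+\nu(X_3)-\eta-2\eps\geq2\nu(X_1)-\eta-6\eps,\]
so that $\nu(X_1)\leq\eta+6\eps$. Since $\xi(e)=0$, it follows that
\[1-\eta\leq\nu(X_1)+\nu(X_2)+\nu(X_3)\leq3\nu(X_1)+4\eps\leq3\eta+22\eps.\]
Combining this with \eqref{eta} gives $1\leq30\eps+1600\eps^2$, and hence $\eps\geq1/100$.
\hfill$\blacksquare$

\subsection{The almost invariant measures}
For $n\geq1$ and $i,j\in\Z$, consider the finite subgroup of $R$ given by
\[R^n_{i,j}=\{x^{-i}y^{-j}f\,|\,f\in\kk[x],\ \deg f\leq3n\},\]
and let $V^n_{i,j}=R^n_{i,j}\times R^n_{i,j}\subset V$.

\begin{lemma}\label{finite}
Let $n\geq1$ and $0\leq i,j\leq n$.

Then $V^n_{i,j}$ is invariant under $\rho$, $\delta$ and $\theta_1$.
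\end{lemma}

{\it Proof.}
Invariance under $\rho$ is clear. The polynomial $x^iy^j$ has degree $i+2j\leq3n$, so $1\in R^n_{i,j}$. This gives invariance under $\theta_1$. It also shows that if $g\in R^n_{i,j}$, then $g+g(1)=x^{-i}y^{-j}f$, for a polynomial $f$ of degree at most $3n$. As $f(1)=0$, this polynomial is divisible by $1+x$. Hence $\partial g\in R^n_{i,j}$, which gives invariance under $\delta$.
\hfill$\blacksquare$

{\bf Proof of Theorem \ref{gap}(2).}
Let $\lambda^n_{i,j}$ be the uniform probability measure on $V^n_{i,j}$, and put
\[\mu_n=\frac1{(n+1)^2}\sum_{0\leq i,j\leq n}\lambda^n_{i,j}.\]
Every point has $\mu_n$-measure at most $4^{-(3n+1)}$. By Lemma \ref{finite}, $\mu_n$ is invariant under $\rho$, $\delta$ and $\theta_1$. Multiplication by $x$ maps $V^n_{i,j}$ onto $V^n_{i-1,j}$, and multiplication by $y$ maps it onto $V^n_{i,j-1}$. Therefore
\[\|q\mu_nq^{-1}-\mu_n\|_1\leq\frac2{n+1},\qquad\text{for } q\in\{x,y\}.\]
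By Corollary \ref{structure}(2), these five automorphisms generate the conjugation action of $G_1(\Gamma)$ on $V$, and the conclusion follows.
\hfill$\blacksquare$

\end{document}
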